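\documentclass[psamsfonts]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\PO}{P\Omega}
\newcommand{\eq}{\mathrm{eq}}

\title{Lie coordinatization over pseudo-finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite structures with a bounded number of types are built out of classical geometries over fields of bounded size, by work of Cherlin and Hrushovski. We consider finite structures equipped with a finite field of arbitrary size, in which the orbits over the field are uniformly coded by field elements and the field carries no extra structure. For every ultraproduct of such structures, we prove that (a) each orbit is coordinatized in finitely many steps by sets internal to the field and by classical geometries, (b) each of these geometries is a geometry of a pure set or is defined over a finite field or a finite extension of the given field, and retains all but finitely many dimensions of its symmetry when parameters are named, and (c) the theory is NSOP$_{1}$. This extends the coordinatization theorem of Cherlin and Hrushovski to pseudo-finite fields.
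\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

The subject of this paper is the structure of finite structures that have few types relative to a field. If the automorphism groups of a family of finite structures have a bounded number of orbits on $m$-tuples for each $m$, then the structures are assembled in boundedly many steps from pure sets and classical geometries. This is the coordinatization theorem of Cherlin and Hrushovski \cite{CH}, which builds on the classification of the primitive case by Kantor, Liebeck, and Macpherson \cite{KLM}. The hypothesis forces the fields of the geometries to be bounded. A classical group over a large field has many orbits on tuples, but there is nothing mysterious about them: by Witt's Lemma, they are parametrized by a definable subset of a power of the field. Hrushovski \cite{Hr93} raised the possibility of a theory that allows infinite fields. With such a theory in view, Kestner and Ramsey \cite{KR} analyzed orthogonal spaces and quadratic geometries over pseudo-finite fields, and showed that they are homogeneous relative to the field and NSOP$_{1}$.

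We prove the general structure theorem that these examples suggest. We call an ultraproduct $M$ of finite structures with a field sort $K$ \emph{quasi-finite over $K$} if the orbits of the automorphism groups over $K$ are definably coded in $K$, and $K$ has only its field structure. No geometry, dimension, or independence relation is assumed to be present. Our main result, Theorem \ref{thm:main}, says that every orbit in such a structure has a finite chain of definable equivalence relations in which each fiber is either internal to $K$ or belongs to an explicit list of geometries. These are Grassmannians and affine spaces attached to a pure set or to an infinite dimensional linear, symplectic, unitary, or orthogonal space, whose field is finite or a finite extension of $K$. Theorem \ref{thm:params} shows that naming parameters costs such a geometry only finitely many dimensions of symmetry. From these two results we deduce, in Theorem \ref{thm:nsop1}, that every structure which is quasi-finite over a field is NSOP$_{1}$. When $K$ is finite, the first theorem is a form of the theorem of Cherlin and Hrushovski, whose results we do not use.

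Earlier work over infinite fields started from particular geometries. Bilinear forms were studied by Granger \cite{Gr} and shown to be NSOP$_{1}$ by Chernikov and Ramsey \cite{CR}, multilinear forms were treated by Chernikov and Hempel \cite{ChH}, and the counting properties of finite symplectic spaces were worked out in \cite{AMSW}. In a different direction, Harrison-Shermoen \cite{HS} axiomatized approximation by simple substructures, and her framework has been developed by Ellman-Aspnes \cite{EA}. There NSOP$_{1}$ follows from assumptions on the limiting behavior of forking, and no coordinatization is obtained. On the group-theoretic side, our geometries are essentially the families of unbounded rank in the classification of primitive groups of bounded orbital diameter by Liebeck, Macpherson, and Tent \cite{LMT}.

Two steps that are immediate when there are finitely many types now need proof. Invariant equivalence relations on the finite structures need not be uniformly definable, and chains of definable ones can be infinite. We therefore coordinatize from the bottom up, starting with a minimal block which is not known to be definable. The main observation is that an invariant metric on such a block, definable or not, cannot be resolved at too many scales, since otherwise the field would have SOP$_{3}$. Combined with consequences of the classification of finite simple groups, this identifies the minimal blocks, and combined with point counting over finite fields, it shows that the process stops. We do not address the other parts of \cite{CH}, such as quasi-finite axiomatizability, nor the case of an algebraically closed field.

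\section{Quasi-finiteness over a field}

\subsection{The basic theory}

Fix a countable many-sorted language with a distinguished sort $K$ carrying the language of rings. Let $(M_{i})_{i<\omega}$ be structures in which every sort is finite and $K$ is a field, and let $\mathcal{U}$ be a non-principal ultrafilter on $\omega$. We put
$$
M=\prod M_{i}/\mathcal{U}, \qquad G=\prod \Aut(M_{i}/K(M_{i}))/\mathcal{U}.
$$
So $K=K(M)$ is a finite or pseudo-finite field, and $G$ acts on $M^{\eq}$ by automorphisms that fix $K$ pointwise. \emph{Definable} means definable in $M^{\eq}$ with parameters.

\begin{defn}\label{def:qf}
We say $M$ is \emph{quasi-finite over $K$} if the following hold.
\begin{enumerate}
\item For each finite product $X$ of sorts there are $m$ and a $K$-definable map $\tau:X\to K^{m}$ whose fibers are the orbits of $G$.
\item Every definable subset of a power of $K$ is definable, with parameters, in the pure field $K$.
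\end{enumerate}
\end{defn}

\begin{rem}
When $K$ is finite, this says that for each $m$ there are boundedly many orbits on $m$-tuples and that they are uniformly definable. Ultraproducts of finite symplectic spaces, orthogonal spaces, and quadratic geometries with Witt defect are quasi-finite over their fields: (1) is Witt's Lemma and (2) follows from quantifier elimination \cite{KR,ChH}. Condition (2) cannot be dropped. Take the $k_{i}$-subsets of a large set, where $k_{i}\to\infty$, and record the sizes of intersections in a prime field with more than $k_{i}$ elements. Then (1) holds, but the theory has the strict order property.
\end{rem}

From now on, $M$ is quasi-finite over $K$. A \emph{$*$-set}, \emph{$*$-group}, or \emph{$*$-map} is an ultraproduct of finite ones along $\mathcal{U}$. Definable sets are $*$-sets. A $*$-set has a cardinality in ${}^{*}\mathbb{N}$, and we set $q=|K|$. All subgroups, blocks, partitions, and metrics below are $*$-objects. Notions from finite group theory, such as primitivity, composition factors, and representations, are applied to them factor by factor, so theorems about finite groups transfer. The words \emph{finite} and \emph{infinite} keep their usual meaning. We write $a\leq b^{O(1)}$ if $a\leq b^{c}$ for some finite $c$, and $a\leq b^{o(1)}$ if $a\leq b^{\varepsilon}$ for every real $\varepsilon>0$. Any expansion of $M$ by countably many $*$-relations is $\aleph_{1}$-saturated. We write $\Gamma_{a}$ for the stabilizer of a tuple $a$, $\Gamma_{B}$ for the setwise stabilizer of a set $B$, and $\Gamma^{B}$ for the group induced on an invariant set $B$.

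The orbits of $G$ on an imaginary sort are the fibers of a definable map to a set interpretable in $K$, which we also call $\tau$. If $e$ is a finite tuple from $M^{\eq}$, the orbits of $G_{e}$ are the fibers of $\tau(e,-)$. So the hypotheses survive naming $e$, and we will often absorb parameters into the language. By an \emph{orbit} we mean an orbit of some $G_{e}$ on a sort of $M^{\eq}$. An \emph{orbital} is an orbit on pairs. Condition (2) holds uniformly in families, because a subset of $K^{m}$ defined with a parameter $b$ depends only on $\tau(b)$.

A \emph{block} of an orbit $X$ of $G$ is a non-empty $*$-subset whose translates partition $X$. If a block $B$ is definable, then the associated equivalence relation is $K$-definable, being the union of the orbitals that meet $B^{2}$. In that case $B$ is an orbit of the stabilizer of its code, and the set $X/B$ of translates of $B$ is an orbit of $G$. For blocks $B\subseteq B'$, we write $B'/B$ for the set of translates of $B$ contained in $B'$, acted on by $G_{B'}$.

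We will need the following about the field.

\begin{fact}\label{fact:psf}
Suppose $K$ is infinite.
\begin{enumerate}
\item $\mathrm{Th}(K)$ is simple and eliminates imaginaries after naming constants \cite{Hr02}. In particular it is NSOP$_{2}$ and NSOP$_{3}$ \cite{Sh}. The latter means that a definable relation $R$ with no directed $3$-cycle has a finite bound on the length of sequences $(a_{i})$ with $R(a_{i},a_{j})$ for all $i<j$.
\item For each definable family of sets interpretable in $K$, there is a finite $C$ such that each member has at most $C$ or at least $q/C$ elements \cite{CDM}.
\item A group definable in $K$ is definably virtually isogenous to the group of $K$-points of an algebraic group over $K$ \cite[Theorem C]{HP}.
\end{enumerate}
\end{fact}

\subsection{Thin orbits}

A \emph{base} for a permutation group is a tuple of points with trivial stabilizer.

\begin{defn}
An orbit $F$ of $G_{e}$ is \emph{thin} if $G_{e}^{F}$ has a finite base.
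\end{defn}

\begin{lem}\label{lem:thin}
A thin orbit $F$ of $G_{e}$ is in definable bijection with a set interpretable in $K$. Every infinite non-abelian composition factor of $G_{e}^{F}$ is a group of Lie type of finite rank over a finite extension of $K$. In particular, there is a finite $r$ such that $\Alt(r)$ is not a section of $G_{e}^{F}$.
\end{lem}

\begin{proof}
Let $\bar{b}$ be a finite base. Then $\tau(e,\bar{b},-)$ is injective on $F$. We identify $g\in G_{e}^{F}$ with $g\bar{b}$. The action is then definable, since $gx=x'$ if and only if $\tau(e,\bar{b},x)=\tau(e,g\bar{b},x')$. Hence $G_{e}^{F}$ is interpretable in $K$. By Fact \ref{fact:psf}, its infinite non-abelian composition factors are those of $\mathbf{H}(K)$ for a connected algebraic group $\mathbf{H}$ over $K$. These have the stated form by the structure theory of algebraic groups and Lang's theorem. Finally, groups of Lie type of bounded rank do not involve arbitrarily large alternating groups.
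\end{proof}

\begin{lem}\label{lem:hull}
Let $B$ be a block of an orbit $X$, and suppose $G_{B}^{B}$ has a finite base. Then $B$ is contained in a thin definable block.
\end{lem}

\begin{proof}
Let $\bar{b}$ be a non-empty finite base. Then $G_{\bar{b}}$ is the pointwise stabilizer of $B$, so it is normalized by $G_{B}$. The set $D$ of fixed points of $G_{\bar{b}}$ in $X$ is definable, and $G_{B}\leq G_{D}$. For $x\in B$, the orbit $G_{D}x$ is therefore a definable block containing $B$. It is contained in $D$, so $\bar{b}$ is a base for it.
\end{proof}

\subsection{Invariant metrics}

Fix an orbit $X$ of $G$. A \emph{metric} on a block $B$ will mean a $G_{B}$-invariant pseudometric with values in ${}^{*}\mathbb{R}$. Neither $B$ nor the metric is assumed to be definable.

\begin{lem}\label{lem:descent}
There is a finite $\ell=\ell(X)$ for which the following is impossible: $d$ is a metric on a block $B$ of $X$, and $x,y_{1},\ldots,y_{\ell}\in B$ satisfy
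$$
y_{j}\in G_{y_{i}}x \quad\text{and}\quad d(x,y_{i})>4\,d(x,y_{j})\qquad\text{for all } i<j.
$$
\end{lem}

\begin{proof}
The set of orbitals on $X$ is interpretable in $K$. For an orbital $o$, let $\Sigma(o)$ be the set of orbitals of pairs $(u,v)$ such that $(u,w),(v,w)\in o$ for some $w$. Let $\Sigma^{2}(o)$ be the union of the sets $\Sigma(o')$ for $o'\in\Sigma(o)$. Define
$$
R(o,o')\iff o'\in\Sigma(o)\ \text{ and }\ o\notin\Sigma^{2}(o').
$$
This relation is definable in $K$. It has no directed $3$-cycle: $R(o_{1},o_{2})$ and $R(o_{2},o_{3})$ give $o_{3}\in\Sigma^{2}(o_{1})$, which contradicts $R(o_{3},o_{1})$. So we may take $\ell$ such that there are no $o_{1},\ldots,o_{\ell}$ with $R(o_{i},o_{j})$ for all $i<j$.

Suppose we are given a configuration as in the statement, and let $o_{i}$ be the orbital of $(x,y_{i})$. An orbital $o$ that meets $B^{2}$ has a well-defined length $d(o)$. Each member of $\Sigma(o)$ also meets $B^{2}$, since $B$ is a block, and has length at most $2d(o)$. For $i<j$, both $(x,y_{i})$ and $(y_{j},y_{i})$ lie in $o_{i}$, so $o_{j}\in\Sigma(o_{i})$. Also $o_{i}\notin\Sigma^{2}(o_{j})$, since $d(o_{i})>4d(o_{j})$. Thus $R(o_{i},o_{j})$ for all $i<j$, a contradiction.
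\end{proof}

Such configurations can be produced by counting.

\begin{lem}\label{lem:density}
Let $d$ be a metric on a block $B$, and let $Z\subseteq B$ be a non-empty $*$-set such that at most $s$ orbitals meet $Z^{2}$. Let $\mathcal{P}_{1}=\{Z\},\mathcal{P}_{2},\ldots,\mathcal{P}_{\ell+1}$ be successively finer partitions of $Z$, where the classes of $\mathcal{P}_{j}$ have diameter at most $r_{j}$. Then there are $j\leq\ell$, a class $C\in\mathcal{P}_{j}$, and $y\in C$ such that at least $(2s)^{-\ell}|C|$ points of $C$ lie within distance $4r_{j+1}$ of $y$.
\end{lem}

\begin{proof}
Suppose not. We construct $Z=Z_{1}\supseteq\cdots\supseteq Z_{\ell+1}$ such that $Z_{j}$ lies in a class of $\mathcal{P}_{j}$ and has density at least $(2s)^{1-j}$ there. Given $Z_{j}$ with $j\leq\ell$, pick $y_{j}\in Z_{j}$ and delete the points within distance $4r_{j+1}$ of $y_{j}$. At least half of $Z_{j}$ remains. The remainder meets at most $s$ orbits of $G_{y_{j}}$, and we keep the largest of these pieces. It has density at least $(2s)^{-j}$ in some class of $\mathcal{P}_{j+1}$, and we let $Z_{j+1}$ be its intersection with that class.

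Pick $x\in Z_{\ell+1}$. If $i<j$, then $x,y_{j}\in Z_{i+1}$. So $y_{j}\in G_{y_{i}}x$ and $d(x,y_{i})>4r_{i+1}\geq 4d(x,y_{j})$, contradicting Lemma \ref{lem:descent}.
\end{proof}

\begin{defn}
Let $d$ be a metric on a block $B$ and let $m$ be finite. An \emph{$m$-cube} in $B$ is a $*$-map $\iota:Y^{m}\to B$, with $Y$ infinite, such that at most $|Y|^{o(1)}$ orbitals meet the square of its image and
$$
h(a,b)\leq d(\iota(a),\iota(b))\leq 2h(a,b)
$$
for all $a,b\in Y^{m}$, where $h$ is the Hamming distance.
\end{defn}

The condition on orbitals holds, for example, if every element of $\Alt(Y)^{m}$ is induced by an element of $G$.

\begin{cor}\label{cor:cube}
No block of $X$ contains a $9^{\ell}$-cube, for any metric.
\end{cor}

\begin{proof}
Let $m=9^{\ell}$, let $Z$ be the image of an $m$-cube, and put $m_{j}=9^{\ell+1-j}$. Let $\mathcal{P}_{j}$ be the partition given by agreement outside the first $m_{j}$ coordinates, and let $r_{j}=2m_{j}$. Since $4r_{j+1}<m_{j}$, a point within distance $4r_{j+1}$ of $y$ agrees with $y$ in one of the first $m_{j}$ coordinates. Such points have density at most $m/|Y|$ in the class of $y$. As $s\leq|Y|^{o(1)}$, this contradicts Lemma \ref{lem:density}.
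\end{proof}

\begin{cor}\label{cor:bigsteps}
Suppose $K$ is infinite. There is no infinite chain $B_{0}\subseteq B_{1}\subseteq\cdots$ of blocks of $X$ with $|B_{j+1}/B_{j}|\geq q^{1/2}$ for all $j$.
\end{cor}

\begin{proof}
The number $s$ of orbitals on $X$ is at most $q^{O(1)}$. From such a chain we could thus select blocks $A_{1}\supseteq\cdots\supseteq A_{\ell+1}$ with $|A_{j}/A_{j+1}|>(2s)^{\ell}$. For distinct $u,v\in A_{1}$, let $d(u,v)=5^{-j}$, where $j$ is maximal such that $u$ and $v$ lie in a common translate of $A_{j}$. Apply Lemma \ref{lem:density} with $\mathcal{P}_{j}=A_{1}/A_{j}$ and $r_{j}=5^{-j}$. A ball of radius $4r_{j+1}$ is a translate of $A_{j+1}$, so we get a contradiction.
\end{proof}

\section{Geometries}

\subsection{The basic theory}

A \emph{space} $J$ is either an infinite $*$-set, called a \emph{pure set}, or an infinite dimensional $*$-vector space over a $*$-field $\F$. In the second case, $J$ carries either no form (the \emph{linear} case) or a non-degenerate alternating, hermitian, or quadratic form. We let $\Omega(J)$ be the corresponding group $\Alt$, $SL$, $Sp$, $SU$, or $\Omega$, and we let $\PO(J)$ be its simple quotient. We put $\kappa=|\F|$, and $\kappa=2$ for a pure set, so that $\kappa\leq|J|^{o(1)}$. Our reference for classical groups is \cite{KL}.

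Besides the O'Nan--Scott theorem \cite{LPS}, we will use the following results, which mostly depend on the classification of finite simple groups.

\begin{fact}\label{fact:groups}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item A primitive group $H$ of degree $n$ has a base of size at most $2\log|H|/\log n+24$ \cite[Theorem 1.1]{HLM}.
\item Let $H$ be an almost simple primitive group of degree $n$ with $|H|>n^{C}$. Then either its socle is alternating and acts on subsets or partitions of the natural set, or its socle is classical and acts on an orbit of one of the following kinds of objects \cite{LS99}:
\begin{enumerate}
\item totally singular or non-degenerate subspaces $U$ of the natural module, where we allow arbitrary subspaces in the linear case and non-singular lines in the orthogonal case in characteristic $2$;
\item in the linear case, pairs $(U,U')$ of subspaces of complementary dimensions with $U\subseteq U'$ or $U\cap U'=0$;
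\item in the symplectic case in characteristic $2$, quadratic forms associated to the given bilinear form.
\end{enumerate}
\item A primitive group of degree $m$ not containing $\Alt(m)$ has order at most $4^{m}$ \cite{PS}.
\item If $J$ is a space, every non-trivial complex representation of $\Omega(J)$ has degree at least $|J|^{2/5}$ \cite{LaS}.
\item Let $H$ be an irreducible primitive linear group on a finite vector space $V$. Then $H$ is semilinear for a vector space structure on $V$ over a finite field $E$, and its $E$-linear part $H'$ preserves a decomposition $V=W_{0}\otimes_{E}\cdots\otimes_{E}W_{r}$, with $r\geq0$, as follows. The projective group induced on $W_{0}$ has order at most $|W_{0}|^{C}$. For $i\geq1$, $H'$ has a normal subgroup $L_{i}$ acting only on $W_{i}$. It is either an alternating group on its fully deleted permutation module, or the perfect residual of a classical group over a subfield of $E$ on its natural module, with scalars extended to $E$. The group induced by $H'$ on $W_{i}$ lies, modulo scalars, in the corresponding symmetric or full classical group \cite[Theorem 1]{LS14}, \cite[Proposition 5.9]{HLM}.
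\end{enumerate}
\end{fact}

Consider the actions in (2) when the natural set or module is a space $J$. Passing to complements or to the dual, we may assume that the size $t$ of the subsets, or the dimension $t$ of $U$, is at most half the size or dimension of $J$. By the standard order formulas, the degree is at least $|J|^{t/6}$ in (a) and (b), and it is at least $2^{|J|/2}$ for partitions. A \emph{Grassmannian} of $J$ is an action on subsets or of type (a) or (b) with $t$ finite, or an action of type (c). So the Grassmannians are exactly the actions in (2) of degree at most $|J|^{O(1)}$.

\begin{defn}\label{def:geom}
A primitive $*$-group $H$ on a set $F$ is \emph{geometric of type $J$} if one of the following holds.
\begin{itemize}
\item[(P)] $F=Y^{k}$, where $k$ is finite and $Y$ is a Grassmannian of $J$. The socle of $H$ is $S=\PO(J)^{k}$, and $H\leq H_{1}\wr\Sym(k)$ for an almost simple primitive group $H_{1}$ on $Y$ with socle $\PO(J)$.
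\item[(A)] $J$ is a vector space, $F$ is an elementary abelian group, and $H=F\rtimes H_{0}$. The group $H_{0}$ has a normal subgroup $S$ which is a direct product of finitely many copies of $\Omega(J)$. Moreover, $F$ is a direct sum of finitely many $S$-submodules, on each of which one factor of $S$ acts as on $J$, up to an automorphism of $\Omega(J)$, and the other factors act trivially.
\end{itemize}
An orbit $F$ of $G_{e}$ is \emph{geometric} if $G_{e}^{F}$ is.
\end{defn}

In both cases $|J|^{1/3}\leq|F|\leq|J|^{O(1)}$. The index of $S$ in $H$ in case (P), or in $H_{0}$ in case (A), is at most $\kappa^{O(1)}$. Indeed, this bound holds for the outer automorphism group of $S$ and, in case (A), for the ring $\mathrm{End}_{S}(F)$. Every automorphism of $\Omega(J)$ is induced by a semilinear map or a duality, so in case (A) each summand is isomorphic to $J$ or its dual as an $S$-set.

\subsection{Subgroups of small index}

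A \emph{tail} of $\Omega(J)$ is a subgroup $\Omega(J')$, where $J'$ is a cofinite subset or a non-degenerate subspace of finite codimension. It is understood to fix the complement or orthogonal complement of $J'$ pointwise, and in the linear case to fix a chosen complement pointwise. In the symplectic case in characteristic $2$, we also allow $J'$ to be equipped with a quadratic form associated to the bilinear form. Note that a tail of a tail is a tail, and that $|J'|\geq|J|^{1-\varepsilon}$ for every real $\varepsilon>0$.

Let $J^{\sharp}$ be $J$ together with its dual in the linear case, and together with its quadratic forms in the symplectic case in characteristic $2$. Each tail has index at most $\kappa^{O(1)}$ in the stabilizer of a finite tuple from $J^{\sharp}$. By Witt's Lemma, each tail has at most $\kappa^{O(1)}$ orbits on any finite power of $J^{\sharp}$. Each Grassmannian is an equivariant image of a subset of such a power.

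\begin{lem}\label{lem:sip}
Every subgroup $\Lambda$ of $\Omega(J)$ of index at most $|J|^{O(1)}$ contains a tail.
\end{lem}

\begin{proof}
Let $\gamma$ be the standard part of $\log_{|J|}|\Omega(J):\Lambda|$. If $\Lambda$ is proper, let $P$ be a maximal subgroup containing it. Then $P$ contains the center, and $|J|^{1/3}\leq|\Omega(J):P|\leq|J|^{O(1)}$ by Fact \ref{fact:groups}(4). As $|\PO(J)|$ exceeds every finite power of $|J|$, Fact \ref{fact:groups}(2) shows that $P$ is the stabilizer of a point in a Grassmannian. So $P$ contains a tail $\Omega(J')$. We have $|\Omega(J'):\Lambda\cap\Omega(J')|\leq|P:\Lambda|$. Replacing $J$ by $J'$ and $\Lambda$ by $\Lambda\cap\Omega(J')$ therefore decreases $\gamma$ by at least $1/3$, and the process stops after finitely many steps.
\end{proof}

If $H$ is geometric on $F$, a \emph{tail} of $H$ is a product of tails of the factors of $S$. We call a subgroup of $H$ \emph{cofinite} if its index is at most $|F|^{O(1)}$. Tails are cofinite.

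\begin{lem}\label{lem:cofinite}
Let $H$ be geometric of type $J$ on $F$ and let $\Lambda\leq H$ be cofinite. Then $\Lambda$ contains a tail, and the normal closure $\Lambda^{0}$ of this tail in $\Lambda$ has the following properties.
\begin{enumerate}
\item $\Lambda^{0}$ has at most $\kappa^{O(1)}$ orbits on $F^{2}$.
\item $|\Lambda:\Lambda^{0}|\leq\kappa^{O(1)}$.
\item $\Lambda^{0}$ has no non-trivial representation of degree less than $|J|^{1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Applying Lemma \ref{lem:sip} in each factor of $S$, we find a tail $L\leq\Lambda$. Then (1) already holds for $L$. For (2), the index $|\Lambda:\Lambda^{0}|$ is at most the number of orbits of $L$ on $H/L$. As an $S$-set, $H/L$ is a union of at most $\kappa^{O(1)}$ sets of the form $S/L'$ in case (P), or $F\times S/L'$ in case (A), with $L'$ a tail. By the remarks on $J^{\sharp}$, the group $L$ has at most $\kappa^{O(1)}$ orbits on each of these. For (3), a non-trivial representation of $\Lambda^{0}$ is non-trivial on a conjugate of some factor of $L$, and Fact \ref{fact:groups}(4) applies.
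\end{proof}

The next lemma is the mixing inequality of Gowers \cite{Go} and Babai, Nikolov, and Pyber \cite{BNP}. We include the proof for the form that we need.

\begin{lem}\label{lem:mixing}
Suppose a finite group $\Gamma$ acts transitively on $Z$ and has no non-trivial representation of degree less than $D$. If $X_{1},X_{2}\subseteq Z$ have densities $\alpha_{1},\alpha_{2}>0$, then the proportion of $g\in\Gamma$ with $X_{1}\cap gX_{2}=\emptyset$ is at most $1/(D\alpha_{1}\alpha_{2})$.
\end{lem}

\begin{proof}
Let $f_{i}=1_{X_{i}}-\alpha_{i}$, and use the uniform probability measure on $Z$. The $f_{i}$ have no component in the trivial representation. By the Schur orthogonality relations, the average of $|\langle f_{1},gf_{2}\rangle|^{2}$ over $g$ is at most $\|f_{1}\|^{2}\|f_{2}\|^{2}/D\leq\alpha_{1}\alpha_{2}/D$. If $X_{1}\cap gX_{2}=\emptyset$, then $\langle f_{1},gf_{2}\rangle=-\alpha_{1}\alpha_{2}$.
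\end{proof}

\begin{lem}\label{lem:definable}
Let $Z$ be a block of an orbit of $G_{c}$. Suppose a subgroup $\Gamma$ of the group induced on $Z$ is transitive, has at most $s$ orbitals, and has no non-trivial representation of degree at most $2s^{2}$. Then $Z$ is definable.
\end{lem}

\begin{proof}
Choose an orbital $o$ of $\Gamma$ in which each point has at least $|Z|/s$ successors. By Lemma \ref{lem:mixing}, each point of $Z$ has a common successor with more than half of the points of $Z$. So any two points of $Z$ are joined by a walk of length four in the undirected graph underlying $o$. The orbital of $G_{c}$ containing $o$ is definable, and none of its edges leaves $Z$. Hence $Z$ is the set of endpoints of walks of length four in that graph starting from a fixed point of $Z$.
\end{proof}

\subsection{Primitive blocks}

In this subsection, $B$ is a block of size $n$ in an orbit $X$, and the group $H=G_{B}^{B}$ is primitive. By Corollary \ref{cor:cube}, it is contradictory to find an $m$-cube in $B$ for every finite $m$.

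\begin{lem}\label{lem:top}
Write the socle of $H$ as $N=N_{1}\times\cdots\times N_{k}$, where the $N_{i}$ are the simple factors if $N$ is non-abelian, and are non-trivial subgroups permuted by $H$ if $N$ is abelian. Then the group $P$ induced by $H$ on the set of factors has order at most $n^{O(1)}$.
\end{lem}

\begin{proof}
Fix $x\in B$ and let $R_{i}=N_{i}\cap N_{x}$. By the O'Nan--Scott theorem, either $N_{x}=\prod R_{i}$, or $N_{x}$ is a product of diagonal subgroups indexed by a partition of $\{1,\ldots,k\}$ into classes of size at least $2$. In both cases $n\geq2^{k}$. The $H_{x}$-set $\prod N_{i}/R_{i}$ has at most $n^{2}$ elements and maps equivariantly onto $B$. Choose a non-trivial coset $s_{i}\in N_{i}/R_{i}$ for each $i$. For $A\subseteq\{1,\ldots,k\}$, let $x_{A}\in B$ be the image of the tuple which is $s_{i}$ for $i\in A$ and trivial elsewhere.

Divide $\{1,\ldots,k\}$ into three parts, so that in the diagonal case each part contains at most half of each class. Let $\Gamma\leq H_{x}$ be the stabilizer of $(s_{i})$ and of each part. Its index is at most $3^{k}n^{2}\leq n^{4}$, and $gx_{A}=x_{gA}$ for $g\in\Gamma$. Suppose the lemma fails. Since $H_{x}$ maps onto $P$, the group $\Gamma$ induces on one of the parts, say $A_{0}$, a group of order greater than $c^{k}$ for every finite $c$.

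We claim that there is an infinite $*$-family $\Delta$ of disjoint subsets of $A_{0}$, all of the same size $b$, on which $\Gamma_{\Delta}$ induces at least $\Alt(\Delta)$. Otherwise, by saturation, the sizes of such families have a finite bound $c\geq16$. By Fact \ref{fact:groups}(3), a primitive group induced by a subgroup of $\Gamma$ on a family of $m$ disjoint subsets of $A_{0}$ then has order at most $c^{m-1}$. An induction on the degree, passing to orbits and to maximal blocks, gives $|\Gamma^{A_{0}}|\leq c^{|A_{0}|-1}$. This contradiction proves the claim.

Let $d(y,z)$ be the least number of non-trivial coordinates of an element of $N$ taking $y$ to $z$. This is a metric on $B$, and $d(x_{A},x_{A'})=|A\triangle A'|$ for $A,A'\subseteq A_{0}$. This equality is clear if $N_{x}=\prod R_{i}$. In the diagonal case, an element taking $x_{A}$ to $x_{A'}$ has the form $s_{A'}us_{A}^{-1}$ with $u\in N_{x}$, in the evident notation. On a class where $u$ is non-trivial, it is non-trivial at every coordinate outside $A_{0}$, and these make up at least half of the class. So the minimum is attained at $u=1$.

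Now choose disjoint infinite $\Delta_{1},\ldots,\Delta_{m}\subseteq\Delta$ of equal size. The map $(\delta_{1},\ldots,\delta_{m})\mapsto x_{\delta_{1}\cup\cdots\cup\delta_{m}}$ is an $m$-cube for the metric $d/b$, a contradiction.
\end{proof}

\begin{prop}\label{prop:primitive}
Either $H$ has a finite base or $H$ is geometric.
\end{prop}

\begin{proof}
Call a group \emph{large} on a set $Y$ if it induces a group of order greater than $|Y|^{c}$ for every finite $c$. Assume $H$ has no finite base. Then $H$ is large on $B$, by Fact \ref{fact:groups}(1).

\textbf{Case 1:} the socle is $T^{k}$, with $T$ non-abelian simple.

If $H$ is of twisted wreath type or of one of the diagonal types, then $n\geq|T|^{k/2}$. So $|H|\leq|\Aut(T)|^{k}|P|\leq n^{4}|P|$, contradicting Lemma \ref{lem:top}. Therefore $B=Y^{k}$ and $T^{k}\leq H\leq H_{1}\wr P$, where $k\geq1$ and $H_{1}$ is almost simple and primitive on $Y$ with socle $T$. By Lemma \ref{lem:top}, $H_{1}$ is large on $Y$. So its action is listed in Fact \ref{fact:groups}(2), and largeness forces $T=\PO(J)$ for a space $J$.

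We first show that $Y$ is a Grassmannian. If not, we will find an $H_{1}$-invariant metric on $Y$ and, for each finite $m$, an $m$-cube in $Y$ on which a subgroup of $T$ induces the product of alternating groups. This suffices, as we may give $B$ the sum metric and place the cube in the first coordinate.

Suppose $J$ is a pure set. Partitions into parts of finite size have $|Y|\geq(|J|!)^{1/3}$, contrary to largeness. So a point $y\in Y$ is a partition with infinite parts, or an infinite subset with infinite complement. In either case it determines two disjoint infinite cells. Choose disjoint infinite sets $\Delta_{1},\ldots,\Delta_{m}$ of equal size, each having one point in the first cell and all its other points in the second. The orbit of $y$ under $\prod\Alt(\Delta_{i})$ is identified with $\prod\Delta_{i}$. Let the distance between two points of $Y$ be the least size of the support of a permutation of $J$ taking one to the other. On this orbit it is twice the Hamming distance.

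Suppose $J$ is a vector space and $y$ is $U$ or $(U,U')$, with $t=\dim U$ infinite. Since $H_{1}$ is large and $|Y|\geq|J|^{t/6}$, the ratio $t/\dim J$ is infinitesimal. We can therefore choose disjoint infinite index sets $\Delta_{1},\ldots,\Delta_{m}$ of equal size and an orthogonal decomposition $J=J_{0}\oplus\bigoplus_{\delta}W_{\delta}$, with $\delta$ ranging over their union, as follows. The $W_{\delta}$ are hyperbolic planes, or lines in the linear case. Each of $U$ and $U'$ is the sum of its intersections with the summands. For each $i$, exactly one $W_{\delta}$ with $\delta\in\Delta_{i}$ meets $U$ non-trivially, and in the case of pairs all the others lie in $U'$. The group $\prod\Alt(\Delta_{i})$, permuting the $W_{\delta}$, lies in $\Omega(J)$, and the orbit of $y$ is identified with $\prod\Delta_{i}$. Let the distance from $U$ to $\tilde{U}$ be $\dim U/(U\cap\tilde{U})$, and in the case of pairs add the same quantity for the second members. This is $H_{1}$-invariant, and on the orbit it is the Hamming distance or twice the Hamming distance.

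So $Y$ is a Grassmannian, and $T$ has at most $\kappa^{O(1)}\leq|Y|^{o(1)}$ orbitals on $Y$. If $k$ were infinite, varying the first $m$ coordinates would give an $m$-cube for the Hamming metric on $Y^{k}$. Hence $k$ is finite and (P) holds.

\textbf{Case 2:} the socle is abelian.

Write $B=V$ and $H=V\rtimes H_{0}$. Choose a decomposition $V=V_{1}\oplus\cdots\oplus V_{k}$ permuted by $H_{0}$, with $k$ maximal. The group $H_{i}$ induced on $V_{i}$ by its stabilizer in $H_{0}$ is an irreducible primitive linear group. Let $A\leq H_{0}$ be the kernel of the action on the summands. By Lemma \ref{lem:top}, $A$ is large on $V$. Since $|A|\leq|A^{V_{1}}|^{k}$, it is large on $V_{1}$, and hence so is $H_{1}$.

Apply Fact \ref{fact:groups}(5) to $H_{1}$, and let $f=\dim_{E}V_{1}$. There are at most $\log_{2}f$ tensor factors of dimension greater than $1$, and at most two of dimension greater than $f^{1/3}$. So $W_{0}$, the factors of dimension at most $f^{1/2}$, the scalars, and the field automorphisms together contribute at most $|V_{1}|^{O(1)}$ to $|H_{1}|$. At most one factor remains. Thus $H_{1}$ has a quasisimple subnormal subgroup $L$, alternating or classical, of index at most $|V_{1}|^{O(1)}$. It is normal, since a distinct conjugate would commute with it and make the index too big. As $L$ is large on $V_{1}$, it has infinite degree or dimension. Over the prime field, $V_{1}$ is a direct sum of some number $t$ of copies of the natural or fully deleted permutation module of $L$.

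Any $H_{1}$-invariant subadditive function $\|\cdot\|$ on $V_{1}$ with $\|{-v}\|=\|v\|$ and $\|0\|=0$ gives a metric on $V$: transport it to each $V_{i}$, and let $d(u,v)=\sum_{i}\|u_{i}-v_{i}\|$. We use this twice.

If $L=\Alt(\Delta)$, let $\|v\|$ be the least size of a set $\Delta'$ such that $\Alt(\Delta\setminus\Delta')$ fixes $v$. Let $(e_{\delta})$ be the basis of the permutation module. Choose $\delta_{0}\in\Delta$ and disjoint infinite $\Delta_{1},\ldots,\Delta_{m}\subseteq\Delta\setminus\{\delta_{0}\}$ of equal size. Then $(\delta_{1},\ldots,\delta_{m})\mapsto\sum_{i}(e_{\delta_{i}}-e_{\delta_{0}})$ is an $m$-cube in one copy of the deleted module. Hence $L=\Omega(J)$ for a vector space $J$, and $V_{1}=J^{t}$.

Next let $\|v\|$ be the length of the $L$-submodule generated by $v$. This is the dimension of the $\F$-span of the coordinates of $v\in J^{t}$. There is an infinite linearly independent family $(u_{\delta})_{\delta\in\Delta}$ in $J$ permuted by a subgroup $\Alt(\Delta)\leq L$. If $t$ were infinite, then with $\Delta_{1},\ldots,\Delta_{m}$ as before, $(\delta_{1},\ldots,\delta_{m})\mapsto(u_{\delta_{1}},\ldots,u_{\delta_{m}},0,\ldots,0)$ would be an $m$-cube. Hence $t$ is finite.

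Let $L^{i}\leq H_{i}$ be the subgroup corresponding to $L$. The group $A^{V_{i}}$ is large and normal in $H_{i}$, so it contains $L^{i}$. Put $A_{1}=A\cap\prod L^{i}$, which is normal in $H_{0}$. The quotient $A/A_{1}$ embeds in $\prod H_{i}/L^{i}$. No $H_{i}/L^{i}$ is big enough to have $\PO(J)$ as a section, so neither does $A/A_{1}$. It follows that $A_{1}$ projects onto each $L^{i}$. A subdirect product of non-abelian simple groups is a product of diagonal subgroups. Therefore $S=[A_{1},A_{1}]$ is a central product of quasisimple groups, and on each $V_{i}$ exactly one of them acts non-trivially, inducing $L^{i}$. Automorphisms of $\PO(J)$ lift to $\Omega(J)$, so any two surjections from one of these groups onto $\Omega(J)$ differ by an automorphism of $\Omega(J)$. Thus $S$ and $V$ have the form required in (A), provided $k$ is finite.

For finite $m\leq k$, the group $S$ has at most $\kappa^{O(1)}\leq|V_{1}|^{o(1)}$ orbits on pairs from $V_{1}\oplus\cdots\oplus V_{m}$. So this set is an $m$-cube for the Hamming metric on $\bigoplus V_{i}$. Hence $k$ is finite and (A) holds.
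\end{proof}

\begin{cor}\label{cor:minimal}
Every orbit with more than one element has a definable block with more than one element which is thin or geometric.
\end{cor}

\begin{proof}
Let $B$ be minimal among the blocks with more than one element, so that $H=G_{B}^{B}$ is primitive. If $H$ has a finite base, apply Lemma \ref{lem:hull}. Otherwise $H$ is geometric. The normal subgroup $H^{0}$ given by Lemma \ref{lem:cofinite} is non-trivial, hence transitive. Since $\kappa\leq|J|^{o(1)}$, Lemma \ref{lem:definable} shows that $B$ is definable.
\end{proof}

\section{Coordinatization}

\subsection{The field of a geometry}

Nothing so far relates the field of a geometric orbit to $K$. We do this by finding a finite dimensional copy of the geometry that is definable and thin.

\begin{prop}\label{prop:field}
Let $F$ be a geometric orbit of type $J$, where $J$ is a vector space over $\F$. Then $\F$ is finite or $*$-isomorphic to a finite extension of $K$.
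\end{prop}

\begin{proof}
Assume $\F$ is infinite and let $H$ be the group on $F$. Choose a non-degenerate subspace $U\leq J$ of sufficiently large finite dimension, together with a complement in the linear case. Let $L$ be the tail of $H$ which, in each factor, acts on the complement of $U$. If $Y$ consists of quadratic forms, we equip the complement with the restriction of one of them. Let $D$ be the set of fixed points of $L$. We claim that the stabilizer of some finite tuple $\bar{z}$ from $D$ fixes $D$ pointwise.

In case (P), we have $D=Y_{U}^{k}$, where $Y_{U}$ is the corresponding Grassmannian of $U$. Finitely many points of $Y_{U}$ determine it as a subset of $Y$: their subspaces span $U$ (and, for pairs, the second members intersect in its complement), or their differences $\beta(v,-)^{2}$ yield vectors $v$ spanning $U$. So the stabilizer of these points in $H_{1}$ preserves $Y_{U}$. The group it induces lies in the normalizer of $\PO(U)$ in $\Sym(Y_{U})$. This normalizer is primitive \cite{KL} and has order at most $\kappa^{O(1)}\leq|Y_{U}|^{O(1)}$, so it has a finite base by Fact \ref{fact:groups}(1). We obtain a finite set $\Sigma\subseteq Y_{U}$, with at least two elements, whose pointwise stabilizer in $H_{1}$ fixes $Y_{U}$ pointwise. Let $\bar{z}$ enumerate $\Sigma^{k}$.

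In case (A), each homogeneous component of the $S$-module $F$ is a vector space over the center of its endomorphism ring, a copy of $\F$, and its stabilizer in $H_{0}$ acts semilinearly. The set $D$ is a sum of finite dimensional subspaces of these components. Let $\bar{z}$ consist of $0$, a basis of each of these subspaces, and the multiples of the basis vectors by a generator of $\F^{\times}$. This proves the claim.

As $L\leq H_{\bar{z}}$, the set $D$ is exactly the set of fixed points of $H_{\bar{z}}$, so it is definable. The group $H_{D}$ is transitive on $D$ with base $\bar{z}$, so $D$ is a thin orbit. Since $S$ in case (P), or $F\rtimes S$ in case (A), is normal in $H$, the infinite group $\PO(U)$ is a composition factor of $H_{D}^{D}$. Lemma \ref{lem:thin} now gives the result.
\end{proof}

\subsection{Finite height}

We will use the following theorem of Schlichting \cite{Sc} and Bergman and Lenstra \cite{BL}, which concerns arbitrary abstract groups.

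\begin{fact}\label{fact:schlichting}
Suppose $\Gamma$ acts transitively on a set and the orbits of $\Gamma_{x}$ have bounded finite size. Then there is a normal subgroup $N$ of $\Gamma$ such that $N\cap\Gamma_{x}$ has finite index in both $N$ and $\Gamma_{x}$.
\end{fact}

\begin{thm}\label{thm:main}
Let $M$ be quasi-finite over $K$, let $e$ be a finite tuple from $M^{\eq}$, and let $X$ be an orbit of $G_{e}$ on a sort of $M^{\eq}$. Then there is a finite chain of definable blocks
$$
\{x\}=B_{0}\subseteq B_{1}\subseteq\cdots\subseteq B_{r}=X
$$
such that each fiber $B_{i+1}/B_{i}$ is either thin, and so internal to $K$, or geometric. The type of each geometric fiber is a pure set or a space over a field which is finite or a finite extension of $K$.
\end{thm}

\begin{proof}
The last sentence is Proposition \ref{prop:field}. We absorb $e$ into the language. Call a block \emph{coordinatized} if it is the top of a chain as in the statement. If $B$ is coordinatized, then the preimage of a coordinatized block of $X/B$ is coordinatized. Suppose $X$ is not coordinatized. By Corollary \ref{cor:minimal}, applied to quotients, every coordinatized block is properly contained in another. If $K$ is finite, then $X$ has finitely many orbitals and we have a contradiction. So assume $K$ is infinite.

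By Corollary \ref{cor:bigsteps}, after replacing $X$ by its quotient by a coordinatized block, we may assume that
\begin{equation}\tag{$\dagger$}
\text{every coordinatized block of $X$ has fewer than $q^{1/2}$ elements.}
\end{equation}
This remains true in further quotients by coordinatized blocks. Fix a strictly increasing chain $(B_{j})_{j<\omega}$ of coordinatized blocks. By Fact \ref{fact:psf}(2), there is a finite $C$ with the following property: for all $y,y'\in X$ and every orbit $Z\subseteq X$ of $G_{y}$ with $|Z|<q^{1/2}$, the group $G_{yy'}$ has at most $C$ orbits on $Z$.

\emph{Claim.} There are finite $m$ and $R$ such that, for all $j>m$ and $y\in B_{j}$, every orbit of $G_{y}$ on $B_{j}/B_{m}$ has at most $R$ elements.

Suppose not, and let $t=C+1$. Then we can select blocks $A_{0}\subseteq\cdots\subseteq A_{t}$ from the chain and, for $1\leq j\leq t$, a point $y_{j}\in A_{j}$ and an orbit $Z_{j}$ of $G_{y_{j}}$ on $A_{j}/A_{j-1}$ with $|Z_{j}|>2tC$. Fix $y\in A_{t}$. For any $g\in G$, the stabilizer of $y$ and the block $gA_{j}$ contains the stabilizer of $y$ and $gy_{j}$. The latter has at most $C$ orbits on $gZ_{j}$, since $gZ_{j}$ is the image of an orbit of $G_{gy_{j}}$ of size less than $q^{1/2}$. So the former fixes a proportion less than $1/2t$ of $gZ_{j}$. Now fix a translate $A$ of $A_{j}$ and average over all $g$ with $gA_{j}=A$. We find that $G_{y}\cap G_{A}$ fixes a proportion less than $1/2t$ of the translates of $A_{j-1}$ in $A$.

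It follows that there is $x\in A_{t}$ such that, for each $1\leq j\leq t$, some $g_{j}\in G_{y}$ preserves the translate of $A_{j}$ containing $x$ and moves the translate of $A_{j-1}$ containing $x$. The points $g_{1}x,\ldots,g_{t}x$ lie in $G_{y}x\subseteq A_{t}$, and they lie in distinct orbits of $G_{yx}$. This contradicts the choice of $C$ and proves the claim.

Let $\bar{x},\bar{y}\in B_{j}/B_{m}$, with representatives $x$ and $y$. The number of orbits of $G_{y}$ on $G_{\bar{y}}\bar{x}$ equals the number of orbits of $G_{\bar{x}\bar{y}}$ on the block $\bar{y}$, since both count the same double cosets. This is at most the number of orbits of $G_{xy}$ on $\bar{y}$. By ($\dagger$) and Fact \ref{fact:psf}(2), it has a finite bound $C'$ which does not depend on $j$. Hence $|G_{\bar{y}}\bar{x}|\leq C'R$.

Replace $X$ by $X/B_{m}$. Then $X$ has blocks, of unbounded size, on which all point stabilizers have orbits of size at most $C'R$. By saturation, there is an infinite block $B$ with this property. Let $x\in B$ and let $N$ be the normal subgroup of $G_{B}$ given by Fact \ref{fact:schlichting}. Then $B'=Nx$ is a finite block, so it is definable and thin. The group $N$ acts trivially on $B/B'$ and has finite index in $G_{B'}=NG_{x}$. So the point stabilizers in the action on $B/B'$ are finite, and this action has a finite base. By Lemma \ref{lem:hull}, $X/B'$ has an infinite thin definable block. By Lemma \ref{lem:thin} and Fact \ref{fact:psf}(2), this block has more than $q^{1/2}$ elements, contradicting ($\dagger$).
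\end{proof}

The theorem can be restated without ultraproducts.

\begin{cor}
Let $\mathcal{C}$ be a class of finite structures whose ultraproducts are quasi-finite over $K$, and fix a sort. There is a constant $c$ such that, for every $M'\in\mathcal{C}$, every orbit of $\Aut(M'/K(M'))$ on this sort has a chain of blocks of length at most $c$, from a point to the whole orbit, as follows. The group on each fiber either has a base of size at most $c$, or has the form \textup{(P)} or \textup{(A)} for a finite set or finite classical space $J$. In the second case, the size or dimension $t$ of the subsets or subspaces, the number of factors, and the number of summands are at most $c$. The field of $J$, if there is one, has at most $c$ elements or is an extension of $K(M')$ of degree at most $c$.
\end{cor}

\begin{proof}
Otherwise, apply Theorem \ref{thm:main} to an ultraproduct of counterexamples for $c=1,2,\ldots$.
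\end{proof}

\subsection{Adding parameters}

The following is the group-theoretic counterpart of stable embeddedness of the geometries.

\begin{thm}\label{thm:params}
Let $F$ be a geometric orbit of $G_{e}$, with group $H$. For every finite tuple $b$ from $M^{\eq}$, the group $G_{eb}^{F}$ is cofinite in $H$, and so contains a tail.
\end{thm}

\begin{proof}
Applying Theorem \ref{thm:main} to the orbit $G_{e}b$, we get a finite chain $G_{e}=\Gamma_{0}\geq\cdots\geq\Gamma_{r}=G_{eb}$ in which $\Gamma_{i+1}$ is the stabilizer of a point in a thin or geometric orbit $F_{i}$ of $\Gamma_{i}$. Assume $\Gamma_{i}^{F}$ is cofinite. We show that $\Gamma_{i+1}^{F}$ is too.

Suppose $F_{i}$ is thin, and let $N\leq\Gamma_{i+1}$ be the kernel of $\Gamma_{i}$ on $F_{i}$. Then $\Gamma_{i}^{F}/N^{F}$ is a quotient of $\Gamma_{i}^{F_{i}}$. By Lemma \ref{lem:cofinite}, $\Gamma_{i}^{F}$ contains a tail. Each of its factors is quasisimple, with a simple quotient that involves all finite alternating groups. By Lemma \ref{lem:thin}, the tail lies in $N^{F}$.

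Suppose $F_{i}$ is geometric of type $J'$. If the kernel of $\Gamma_{i}$ on $F$ acts non-trivially on $F_{i}$, then it acts transitively, by primitivity, and so $\Gamma_{i+1}^{F}=\Gamma_{i}^{F}$. Otherwise $\Gamma_{i}^{F_{i}}$ is a quotient of $\Gamma_{i}^{F}$, so $T=\PO(J')$ is a section of $\Sym(F)$. Take a minimal subgroup of $\Sym(F)$ that maps onto $T$. One of its point stabilizers is proper, and the image of this stabilizer is a proper subgroup of $T$ of index at most $|F|$. By Fact \ref{fact:groups}(4), $|J'|\leq|F|^{3}$. Hence $|\Gamma_{i}:\Gamma_{i+1}|=|F_{i}|\leq|F|^{O(1)}$.
\end{proof}

\section{Neostability}

By a theorem of Mutchnik \cite{Mu}, a theory is NSOP$_{1}$ if and only if it is NSOP$_{2}$. We will work with the second condition, one fiber at a time.

\subsection{Trees and fibrations}

\begin{defn}
Let $X$ be a definable set and $\varphi(x;y)$ a formula. A \emph{$\varphi$-tree on $X$} is a family $(b_{\eta})_{\eta\in2^{<\omega}}$ such that $\varphi(x;b_{\eta})\wedge\varphi(x;b_{\nu})$ is inconsistent whenever $\eta$ and $\nu$ are incomparable, while along each branch the formulas $\varphi(x;b_{\eta})$ have a common solution in $X$. We say $X$ is \emph{NSOP$_{2}$} if there is no $\varphi$-tree on $X$ for any $\varphi$.
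\end{defn}

As $M$ is $\aleph_{1}$-saturated, $\mathrm{Th}(M)$ is NSOP$_{2}$ if and only if every finite product of sorts is. Sets interpretable in $K$ are NSOP$_{2}$, by Fact \ref{fact:psf}(1) and Definition \ref{def:qf}(2). Hence so are thin orbits.

The next lemma adapts the argument by which Chernikov and Ramsey \cite{CR} reduce SOP$_{2}$ to a single variable. We need to keep track of where the parameters lie.

\begin{lem}\label{lem:fibration}
Let $f:X\to Y$ be definable, with $Y$ NSOP$_{2}$, and let $W$ be a $*$-set. If there is a $\varphi$-tree on $X$ with parameters in $W$, then there is a $\varphi$-tree on some fiber of $f$ with parameters in $W$. In particular, if $Y$ and all fibers of $f$ are NSOP$_{2}$, then so is $X$.
\end{lem}

\begin{proof}
Name the parameters defining $f$, $X$, and $Y$. The tree $\omega^{<\omega}$ embeds in $2^{<\omega}$, preserving comparability and incomparability. By the modeling theorem \cite{KKS,TT}, applied in $(M,W)$, we may assume the given tree is indexed by $\omega^{<\omega}$ and is strongly indiscernible. This means that the type of a tuple of parameters depends only on the quantifier-free type of its indices with respect to the tree order, the meet, and the lexicographic order. For a finite chain $s$ of indices, let $E(s)\subseteq Y$ be the image under $f$ of the set of $x\in X$ satisfying $\varphi(x;b_{\eta})$ for all $\eta\in s$.

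For $\sigma=\sigma_{1}\cdots\sigma_{k}\in2^{k}$, put $\tilde{\sigma}=0\sigma_{1}0\sigma_{2}\cdots0\sigma_{k}$, and let $s_{\sigma}$ be the chain of all $\tilde{\rho}$ with $\rho$ an initial segment of $\sigma$. For a finite chain $I$ of non-empty sequences, let
$$
D_{k}(I)=\bigcap_{\sigma\in2^{k}}E\big(s_{\sigma}\cup\{\tilde{\sigma}^{\frown}\xi:\xi\in I\}\big).
$$
We show by induction on $k$ that every $D_{k}(I)$ is non-empty. By indiscernibility, this depends only on $k$ and $|I|$. The case $k=0$ is the consistency of branches.

Assume the statement for $k$ and fix $m$. For non-empty $\nu\in2^{<\omega}$, define $h(\nu)$ by $h(i)=0i$ for $i\in\{0,1\}$ and $h(\nu^{\frown}i)=h(\nu)^{\frown}0^{m+1}{}^{\frown}i$. Put $I_{\nu}=\{h(\nu)^{\frown}0^{j}:j\leq m\}$. The sets $D_{k}(I_{\nu})$ are uniformly definable subsets of $Y$. Along a branch, the union of finitely many $I_{\nu}$ is a chain, so these sets have the finite intersection property by induction. Since $Y$ is NSOP$_{2}$, there are incomparable $\nu,\nu'$ with $D_{k}(I_{\nu})\cap D_{k}(I_{\nu'})\neq\emptyset$. For any such pair, the chains $I_{\nu}$ and $I_{\nu'}$ branch at a node strictly below both and strictly above the root. So indiscernibility gives $D_{k}(I_{0})\cap D_{k}(I_{1})\neq\emptyset$. This intersection is $D_{k+1}(\{0^{j}:1\leq j\leq m\})$, which completes the induction.

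By saturation, some $y\in Y$ lies in $E(s_{\sigma})$ for all $\sigma\in2^{<\omega}$. Then $(b_{\tilde{\sigma}})_{\sigma\in2^{<\omega}}$ is a $\varphi$-tree on $f^{-1}(y)$.
\end{proof}

\subsection{NSOP$_{1}$}

\begin{prop}\label{prop:geomnsop}
Every geometric orbit is NSOP$_{2}$.
\end{prop}

\begin{proof}
Let $F$ be a geometric orbit of type $J$, with group $H$, and put $n=|F|$. We absorb its parameters into the language. We treat the case where $\kappa$ is finite first, so in the other case we may assume that geometric orbits with finite $\kappa$ are NSOP$_{2}$. In either case, we have the following:
\begin{equation}\tag{$\ddagger$}
\text{every orbit with at most $\kappa^{O(1)}$ elements is NSOP$_{2}$.}
\end{equation}
This is trivial if $\kappa$ is finite. Otherwise $\kappa\leq q^{O(1)}$, by Proposition \ref{prop:field}. The same proposition shows that a geometric orbit over an infinite field has more than $q^{c}$ elements for every finite $c$. So the fibers of an orbit as in ($\ddagger$) are thin or are geometric with finite $\kappa$, and ($\ddagger$) follows from Theorem \ref{thm:main} and Lemma \ref{lem:fibration}.

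Suppose there is a $\varphi$-tree on $F$. Fix a real $\varepsilon>0$ with $n^{11\varepsilon}<|J|^{1/3}$. For a finite tuple $c$, write $H_{c}$ for $G_{c}^{F}$, and define
$$
\rho_{c}(b)=\log_{n}|H_{c}:H_{c}\cap H_{b}|.
$$
By Theorem \ref{thm:params}, $\rho_{\emptyset}(b)$ is finite for each $b$. Its maximum over the sort of the parameters of $\varphi$ is attained, so it is finite too. Let $r$ be the infimum of the real numbers $r'$ such that, for some $c$ and some $\varphi$-tree on $F$, we have $\rho_{c}(b_{\eta})\leq r'$ for all $\eta$. The cone above any node of a $\varphi$-tree is again a $\varphi$-tree. So for every tuple $c'$, every cone of every $\varphi$-tree on $F$ has a node with $\rho_{c'}(b_{\eta})>r-\varepsilon$.

Choose $c$ and a $\varphi$-tree on $F$ with parameters in $W=\{b:\rho_{c}(b)\leq r+\varepsilon\}$. Let $\Lambda=H_{c}$ and let $\Lambda^{0}$ be as in Lemma \ref{lem:cofinite}, so that $|\Lambda:\Lambda^{0}|\leq\kappa^{O(1)}\leq n^{\varepsilon/2}$. Applying Lemma \ref{lem:fibration} to $\tau(c,-)$, we may assume the tree is on a single orbit $Z$ of $\Lambda$. The orbits of $\Lambda^{0}$ on $Z$ are blocks, and they are definable by Lemmas \ref{lem:cofinite} and \ref{lem:definable}. The set of these blocks is NSOP$_{2}$ by ($\ddagger$). Applying Lemma \ref{lem:fibration} again, we obtain a $\varphi$-tree $(b_{\eta})$, with parameters in $W$, on a single orbit $Z^{0}$ of $\Lambda^{0}$. Put
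$$
\Lambda_{\eta}=\Lambda\cap H_{b_{\eta}},\qquad X_{\eta}=\varphi(Z^{0};b_{\eta}).
$$
Then $|\Lambda:\Lambda_{\eta}|\leq n^{r+\varepsilon}$, and $X_{\eta}$ is invariant under $\Lambda_{\eta}\cap\Lambda^{0}$.

\emph{Claim.} For each tuple $c'$ extending $c$, every cone has a node $\eta$ with $\rho_{c'}(b_{\eta})>r-\varepsilon$ and $|X_{\eta}|\geq n^{-4\varepsilon}|Z^{0}|$.

Take a finite $m>1/\varepsilon$. Choose an increasing chain $\eta_{1},\ldots,\eta_{m}$ in the cone such that $\rho_{c_{j}}(b_{\eta_{j}})>r-\varepsilon$, where $c_{j}=c'b_{\eta_{1}}\cdots b_{\eta_{j-1}}$. Recall that $|A:A\cap B|$ can only decrease when $A$ is replaced by a subgroup. So $\rho_{c'}(b_{\eta_{j}})>r-\varepsilon$ for each $j$. Also, since $H_{c_{j}}\leq\Lambda\cap\bigcap_{i<j}\Lambda_{\eta_{i}}$, the index of $\bigcap_{j}\Lambda_{\eta_{j}}$ in $\Lambda$ is at least $n^{m(r-\varepsilon)}$. Let $x\in\bigcap_{j}X_{\eta_{j}}$. As $|\Lambda:\Lambda_{x}|\leq n$, we get
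$$
n^{m(r-\varepsilon)}\leq n\prod_{j}|\Lambda_{x}:\Lambda_{x}\cap\Lambda_{\eta_{j}}|.
$$
So $|\Lambda_{x}:\Lambda_{x}\cap\Lambda_{\eta}|\geq n^{r-2\varepsilon}$ for some $\eta=\eta_{j}$. Therefore
$$
|\Lambda_{\eta}x|=\frac{|\Lambda:\Lambda_{x}|\cdot|\Lambda_{x}:\Lambda_{x}\cap\Lambda_{\eta}|}{|\Lambda:\Lambda_{\eta}|}\geq n^{-3\varepsilon}|Z|.
$$
The orbit of $x$ under $\Lambda_{\eta}\cap\Lambda^{0}$ is contained in $X_{\eta}$, and it is smaller than $\Lambda_{\eta}x$ by a factor of at most $|\Lambda:\Lambda^{0}|$. This proves the claim.

Use the claim to choose $\eta$ above $0$ with $c'=c$, and then $\nu$ above $1$ with $c'=cb_{\eta}$. Since $H_{cb_{\eta}}\leq\Lambda_{\eta}$, we have $|\Lambda_{\eta}:\Lambda_{\eta}\cap\Lambda_{\nu}|\geq n^{r-\varepsilon}$. Hence $|\Lambda_{\eta}\Lambda_{\nu}|\geq n^{-2\varepsilon}|\Lambda|$, and the set
$$
Q=(\Lambda_{\eta}\cap\Lambda^{0})(\Lambda_{\nu}\cap\Lambda^{0})
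$$
has at least $|\Lambda_{\eta}\Lambda_{\nu}|/|\Lambda:\Lambda^{0}|^{2}\geq n^{-3\varepsilon}|\Lambda^{0}|$ elements. The nodes $\eta$ and $\nu$ are incomparable, so $X_{\eta}\cap X_{\nu}=\emptyset$. By invariance, $X_{\eta}\cap gX_{\nu}=\emptyset$ for every $g\in Q$. Lemma \ref{lem:mixing}, applied to $\Lambda^{0}$ acting on $Z^{0}$, now gives $n^{-3\varepsilon}\leq n^{8\varepsilon}/|J|^{1/3}$. This contradicts the choice of $\varepsilon$.
\end{proof}

\begin{thm}\label{thm:nsop1}
If $M$ is quasi-finite over $K$, then $\mathrm{Th}(M)$ is NSOP$_{1}$.
\end{thm}

\begin{proof}
Thin orbits are NSOP$_{2}$, and so are geometric orbits by Proposition \ref{prop:geomnsop}. By Theorem \ref{thm:main} and repeated use of Lemma \ref{lem:fibration}, every orbit is NSOP$_{2}$. Applying Lemma \ref{lem:fibration} to $\tau$ shows that every finite product of sorts is NSOP$_{2}$. So $\mathrm{Th}(M)$ is NSOP$_{2}$, and hence NSOP$_{1}$ by \cite{Mu}.
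\end{proof}

\begin{rem}
Since NSOP$_{1}$ passes to reducts, this includes the pseudo-finite orthogonal spaces and quadratic geometries of \cite{KR}, with or without the Witt defect. The conclusion cannot be improved to simplicity. In an infinite dimensional symplectic space over an infinite field, the formulas $\beta(x,v_{i})=\alpha_{j}$, with the $v_{i}$ linearly independent and the $\alpha_{j}$ distinct, witness TP$_{2}$.
\end{rem}

\end{document}
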